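\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\poly}{poly}
\newcommand{\rays}{\textsc{rays}}
\newcommand{\light}{\textsc{light}}
\newcommand{\seeds}{\textsc{seeds}}
\newcommand{\walk}{\textsc{walk}}

\title{Listing the Vertices of a Polytope in Polynomial Space\\ and Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The vertices of a polytope are the maximal solutions of a hereditary set system on its inequalities. Reverse search lists them efficiently and without storing them when the polytope is simple. On degenerate polytopes, the known low-memory algorithms can spend exponential time per vertex. We give a deterministic algorithm for arbitrary polytopes that (i)~uses space polynomial in the input alone, and (ii)~lists the $m$ vertices of a polytope with $n$ inequalities in dimension $d$, each exactly once, in time $n^{O(\sqrt{d\log n\log m})}$ times a polynomial in the input length. The exponent is $o(d)$ whenever $\log n\log m=o(d)$. The bound also holds incrementally, with $m$ replaced by the number of vertices printed so far. The same result follows for convex hulls and for the extreme rays of cones.
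\end{abstract}

\section{Introduction}
\label{sec:intro}

Passing from the inequalities of a polytope to its vertices is one of the oldest listing problems. Its polar form is the convex hull problem, and its conic form includes listing the elementary modes of a metabolic network~\cite{acuna}. The output can be exponentially larger than the input. One therefore asks for a running time governed by the actual output size and, following Fukuda~\cite{fukuda}, for a memory bound that does not depend on the output at all.

Reverse search~\cite{af} was invented to meet both demands for this problem, and it does so for simple polytopes. It has since become a standard tool for listing maximal solutions. Conte, Grossi, Marino and Versari~\cite{cgmv} extended it to all strongly accessible set systems, with polynomial space and a delay exponential in the largest solution size. In this paper we break that exponential dependence for the set systems of arbitrary polytopes, keeping polynomial space.

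\paragraph*{Polytopes as set systems.}
Let $A$ be a rational $n\times d$ matrix of rank $d$ and bit length $\ell$, with $n\ge2$, and suppose that the cone $\{x:Ax\ge0\}$ is not $\{0\}$. Call a set $I$ of rows \emph{good} if some nonzero point of the cone is tight on all rows in $I$. This property is hereditary and can be tested by linear programming. The maximal good sets are exactly the sets of tight rows of the extreme rays. After homogenization, the vertices of a polytope are the extreme rays of such a cone. From now on we say \emph{ray} for extreme ray, and $m$ denotes their number. Logarithms are binary.

\paragraph*{Open problems.}
Whether the rays can be listed in time polynomial in $\ell$ and $m$ is a long-standing question~\cite{abs,kp}. The general polynomial-space methods pay for every feasible basis~\cite{af}, for every face~\cite{flm}, or for all subsets of a solution~\cite{cgmv}. Each of these costs can be exponential in $d$ while $m$ is polynomial. We know of no published algorithm for arbitrary polytopes that is subexponential in $d$ whenever the output is, even with unlimited memory.

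\paragraph*{Results.}
We obtain such a bound in polynomial space.

\begin{theorem}
\label{thm:main}
There is a deterministic algorithm that prints each ray of $\{x:Ax\ge0\}$ exactly once and uses $\poly(\ell)$ space. For every $i\ge2$, within time
\[
n^{O(\sqrt{d\log n\log i})}\poly(\ell)
\]
it has either printed $i$ rays, or printed all of them and stopped.
\end{theorem}

For example, let $n$ and $\ell$ be polynomial in $d$ and let $m\le2^{d^{1-\varepsilon}}$. Then the total time is $2^{O(d^{1-\varepsilon/2}\log^{3/2}d)}$, and the memory stays polynomial although the output need not be. The algorithm is not told $m$, and it assumes nothing about degeneracy or the size of the coefficients. It is not output-polynomial, and it does not have polynomial delay.

\paragraph*{Techniques.}
We call a ray \emph{heavy} if it is slack on many inequalities, and \emph{light} otherwise. The neighbors of a heavy ray are the rays of a cone with noticeably fewer inequalities. So recursion lets us walk among heavy rays, and a universal exploration sequence does this without remembering where it has been. The light rays lie in a small family of faces, each of which has lost a quarter of the inequalities. They too are found by recursion.

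The difficulty is that the heavy rays may form many connected components, and we cannot afford to pass through a light ray to get from one to another. Our main structural result (Theorem~\ref{thm:seeds}) shows that every component contains a \emph{seed}: a ray that linear programming finds from roughly $\sqrt d$ light rays and roughly $\sqrt d$ inequalities. Seeds are defined without reference to what has already been printed, so no list has to be stored.

\section{Related work}
\label{sec:related}

\paragraph*{Vertex enumeration.}
Chazelle's algorithm~\cite{chazelle} takes time $O(n\log n+n^{\lfloor D/2\rfloor})$ in fixed dimension $D$, which is optimal in the worst case. In variable dimension, Avis, Bremner and Seidel~\cite{abs} give polytopes on which the main families of algorithms are superpolynomial in input plus output. Output-polynomial algorithms exist for simple~\cite{af}, simplicial~\cite{bfm} and $0/1$-polytopes~\cite{bl,fink}. Allamigeon, Id-Sahra and Strub~\cite{ais} certify a vertex list using a certificate built from the output of reverse search. For unbounded polyhedra, listing the vertices \emph{alone} is NP-hard~\cite{kbbeg,begt}; our $m$ counts vertices and extreme directions together.

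\paragraph*{Frameworks for maximal solutions.}
For hereditary systems, Lawler, Lenstra and Rinnooy Kan~\cite{llr} reduce listing to a restricted problem, and~\cite{cgmv} does so in polynomial space for the larger class of commutable systems. No efficient algorithm is known for the restricted problem of a cone. This leaves the general delay bound of~\cite{cgmv}, which is $2^q\poly(\ell)$, where $q\ge d-1$ is the largest number of rows tight at a ray. Table~\ref{tbl} compares the polynomial-space bounds.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|}
\hline
\textsc{method} & \textsc{total time, up to $\poly(\ell)$}\\
\hline
Reverse search~\cite{af} & number of feasible bases\\
Backtracking over faces~\cite{flm} & number of faces\\
Strongly accessible systems~\cite{cgmv} & $2^q m$\\
This work & $n^{O(\sqrt{d\log n\log(m+1)})}$\\
\hline
\end{tabular}
\caption{Polynomial-space algorithms for arbitrary cones.}
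\label{tbl}
\end{table}

\paragraph*{Ideas we build on.}
Computing neighbors recursively is the gift-wrapping or adjacency decomposition method~\cite{ck,bds}. There, Balinski's connectivity theorem allows one to skip a few of the hardest vertices~\cite{bds}; we skip all light rays, however many there are. Separating heavy from light objects is in the spirit of Fredman and Khachiyan's dualization algorithm~\cite{fk}. The chain of faces in Section~\ref{sec:seeds} is a branch of the backtracking trees of~\cite{flm,bl}. The walk uses Reingold's theorem~\cite{reingold}.

\section{Enumeration Framework for Polyhedral Cones}
\label{sec:framework}

\subsection{Roadmap}

Section~\ref{sec:obstacles} describes the two ways in which we pass to a smaller cone. Sections~\ref{sec:light} and~\ref{sec:heavy} use them for light and heavy rays, respectively. Section~\ref{sec:seeds} supplies a starting point in every heavy component. Section~\ref{sec:memory} assembles the algorithm and bounds its time and space.

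\subsection{Using recursion: initial obstacles}
\label{sec:obstacles}

We work with the slack vectors $z=Ax$. A \emph{system} is a subspace $L\subseteq\mathbb R^E$ that contains a strictly positive vector. Its cone is $C=L\cap\mathbb R^E_{\ge0}$, and $\nu=|E|$ is its \emph{size}. The input becomes a system after we find, by linear programming, the coordinates that vanish on the whole cone, set them to zero and delete them. A ray is determined by its support, and is stored as such.

For a face $F$ and $S\subseteq E$, put $F_S=\{z\in F:z_i=0\text{ for all }i\in S\}$. Two rays are \emph{neighbors} if they generate a two-dimensional face. We use the following standard facts.

\begin{fact}
\label{fact}
Let $Q\subseteq F$ be faces of $C$.
\begin{enumerate}
\item $Q=F_S$ for some $S$ with $|S|\le\dim F-\dim Q$.
\item If a linear function $y$ vanishes on $Q$ and is negative somewhere on $F$, then $F$ has a face $Q'\supset Q$ of dimension $\dim Q+1$ with $y<0$ on $Q'\setminus Q$.
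\item A set of rays of $F$ that spans $\lin F$ can be computed in polynomial time.
\end{enumerate}
\end{fact}
\begin{proof}
For (1), the coordinates vanishing on $Q$ cut $\lin Q$ out of $\lin F$; choose a minimal subset that does so. For (2), the image of $F$ modulo $\lin Q$ is a pointed cone whose rays are the images of the faces $Q'\supset Q$ of dimension $\dim Q+1$. The function $y$ is defined on this quotient, so it is negative on one of those rays. For (3), as long as the rays found do not span, take a linear function that vanishes on them but not on $F$. Maximize and minimize it over $\{z\in F:\sum_i z_i=1\}$. One of the two optimal vertices gives an independent ray.
\end{proof}

The \emph{restriction} $L|F$ to a nonzero face $F$ is $\lin F$, with the coordinates that vanish on $F$ deleted. Its rays are those of $F$. If $\dim L\ge2$, the \emph{contraction} $L/u$ by a ray $u$ is obtained from $L$ by deleting the coordinates in $\supp u$. A \emph{minor} is the result of any sequence of these operations.

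\begin{lemma}
\label{lem:minors}
The rays of $L/u$ correspond bijectively to the neighbors of $u$. Every minor of the input is described by two subsets of the rows, and has dimension at most $d$. Its rays can be lifted injectively to rays of the input. The correspondence and the lifting take $\poly(\ell)$ time.
\end{lemma}
\begin{proof}
Since $u$ is extreme, the vectors of $L$ supported in $\supp u$ are the multiples of $u$. If $z\in L$ is nonnegative outside $\supp u$, then $z+cu\in C$ for large $c$. Hence the cone of $L/u$ is $C$ modulo $\lin u$, and its rays correspond to the two-dimensional faces containing $u$. A ray with support $Y$ corresponds to the face of vectors supported in $Y\cup\supp u$, whose second ray is found by linear programming.

By induction, a minor is obtained from the input subspace by setting a set $I$ of coordinates to zero and keeping a set $E'$ of the others. Its cone is the projection of the input face $C_I$ onto $E'$. Given a ray of the minor with support $Y$, choose a ray of $C_{I\cup(E'\setminus Y)}$ that is nonzero on $E'$. The support of this ray meets $E'$ exactly in $Y$, so the lifting is injective.
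\end{proof}

In particular, no minor has more than $m$ rays, and bit lengths do not grow along the recursion.

Contracting at every ray would explore the whole graph of the cone, but it makes no useful progress at rays of small support. Fix an integer $\tau\ge4$. In a system of size $\nu$, a ray $u$ is \emph{light} if $|\supp u|\le\nu/\tau$, and \emph{heavy} otherwise. We contract only at heavy rays, so that the size drops below $(1-1/\tau)\nu$. The \emph{heavy graph} has the heavy rays as nodes and joins neighbors.

\begin{example}
\label{ex:bipyramid}
Let $L$ consist of the $2\times p$ matrices with entries $\alpha_j+\beta_i$, where $p\ge\tau$. Its cone is the cone over a bipyramid. The rays are the indicator matrices of the two rows, which are heavy, and of the $p$ columns, which are light. The two rows are not neighbors, so the heavy graph is disconnected.
\end{example}

\subsection{Using recursion: light rays}
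\label{sec:light}

\begin{lemma}
\label{lem:light}
Consider a system of size $\nu$ and dimension at most $d$. In polynomial space we can generate a family $\mathcal C$ of nonzero faces such that every light ray lies in one of them, and each has at most $3\nu/4$ coordinates that do not vanish on it. This takes polynomial time for each of at most $\nu(\nu+1)^{4d/\tau}$ candidates.
\end{lemma}
\begin{proof}
Regard the coordinates as linear functions on $L$; none of them is zero. Let $E_1=E$, let $B_j\subseteq E_j$ be a basis of the span of $E_j$, and let $E_{j+1}=E_j\setminus B_j$. The candidates are the faces
\[
C_{(B_j\setminus D)\cup D'},\qquad D,D'\subseteq E,\quad |D|,|D'|\le2d/\tau .
\]
We keep those that are nonzero and have at most $3\nu/4$ nonvanishing coordinates.

Let $x$ be a light ray with support $X$. Let $r$ be the least index with $|B_1|+\dots+|B_r|\ge\nu/2$. Then
\[
\sum_{j\le r}|B_j\cap X|\le\frac{\nu}{\tau}\le\frac2\tau\sum_{j\le r}|B_j|,
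\]
so for some $j\le r$ the set $D=B_j\cap X$ has at most $2|B_j|/\tau\le2d/\tau$ elements. The set $E_j\setminus X$ has rank at most $|B_j|$ and contains the independent set $B_j\setminus D$. We can therefore extend $B_j\setminus D$ to a basis of it by a set $D'\subseteq E_j\setminus X$ with $|D'|\le|D|$.

The corresponding candidate contains $x$, and every coordinate in $E_j\setminus X$ vanishes on it. By the choice of $r$, the remaining coordinates number at most $|E\setminus E_j|+|X|<\nu/2+\nu/\tau\le3\nu/4$.
\end{proof}

\subsection{Using recursion: heavy rays}
\label{sec:heavy}

In a $3$-regular graph, number the three edges at each node by \emph{ports} $0,1,2$. A sequence $\sigma_1,\sigma_2,\ldots\in\{0,1,2\}$ and an initial directed edge define a walk: at step $j$, having entered a node through port $p$, leave it through port $p+\sigma_j\bmod3$.

\begin{theorem}[Reingold~\cite{reingold}]
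\label{thm:reingold}
Given $N$, one can generate in $O(\log N)$ space a sequence of length $N^{O(1)}$ whose walk visits all nodes of every connected $3$-regular graph with at most $N$ nodes, for every port numbering and every initial edge.
\end{theorem}

To cover all sizes up to $N$, one concatenates the sequences for the individual sizes. We order rays lexicographically by support. A \emph{neighbor query} at $u$ asks for the first heavy neighbor of $u$, or for the one that cyclically follows or precedes a given one.

\begin{lemma}
\label{lem:walk}
Given $M\ge2$ and a heavy ray $s$, a procedure $\walk(s)$ prints $s$ and other rays of its component in the heavy graph, possibly with repetitions. It takes $M^{O(1)}$ steps, each with at most one neighbor query at a heavy ray, and stores $O(\nu+\log M)$ bits. If it prints at most $M$ distinct rays, and each of them has at most $M$ neighbors, then it prints the whole component.
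\end{lemma}
\begin{proof}
If $s$ has no heavy neighbor, print it and stop. Otherwise, replace each ray $u$ of the component by a cycle on the triples $(u,v,c)$, where $v$ is a heavy neighbor of $u$ and $c\in\{0,1,2\}$, ordered by $v$ and then by $c$. Ports $0$ and $1$ move along this cycle, and port $2$ joins $(u,v,c)$ to $(v,u,c)$. The result is a simple $3$-regular graph in which a step needs at most one neighbor query. Starting on an edge of the cycle of $s$, follow the sequence of Theorem~\ref{thm:reingold} for $N=18M^2$, and print $u$ at each triple $(u,v,c)$ visited.

Suppose that the two bounds hold and that some ray of the component is not printed. The cycles of the printed rays have at most $3M^2$ nodes in total. Some edge leaves this set of nodes, and the walk uses no such edge. Delete all other nodes, and attach each leaving edge to the degree-two node of a fresh copy of $K_4$ with one edge subdivided. We obtain a connected $3$-regular graph with at most $3M^2+15M^2$ nodes. The walk is unchanged in this graph and misses the new nodes, contradicting Theorem~\ref{thm:reingold}.
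\end{proof}

\section{Seeds for the Heavy Components}
\label{sec:seeds}

Fix an integer $t$ with $1\le t\le d$, and put $k=\lceil(d/t)\ln n\rceil$. Consider a system of size $\nu\le n$ and dimension at most $d$, with coordinates $1,\dots,\nu$.

\begin{definition}
\label{def:seed}
For a set $W$ of at most $k$ light rays and $0\le j\le\nu$, let
\[
I(W,j)=\{i\le j: w_i=0\text{ for all }w\in W\}.
\]
A \emph{test face} is a face $C_{I(W,j)\cup S}$ with $|S|\le t+1$. The \emph{seeds} are the rays in the spanning sets that Fact~\ref{fact}(3) computes for the test faces.
\end{definition}

A set $V$ of rays is \emph{closed} if it contains all neighbors of each of its heavy members. Relative to $V$, a face $F$ is \emph{complete} if all its rays belong to $V$. It is \emph{deficient} if the rays of $V$ in $F$ do not span $\lin F$. If $V$ contains all seeds, then no test face is deficient.

\begin{example}
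In Example~\ref{ex:bipyramid}, let $V$ consist of the columns and the first row. It is closed, and it spans $L$. However, setting the entry $(1,1)$ to zero gives a test face generated by the second row and $p-1$ columns. This face is deficient, and the second row is a seed.
\end{example}

The key lemma says that, unless a deficient face is close by, a few light rays are slack on all the coordinates that define complete faces.

\begin{lemma}
\label{lem:key}
Let $V$ be closed, and let $F$ be a face that is not complete. Let $G$ be a set of coordinates such that $F_{\{i\}}$ is complete for every $i\in G$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] $F_S$ is deficient for some $S$ with $|S|\le t$.
\item[(b)] There is a set $W$ of at most $k$ light rays of $F$ such that every $i\in G$ lies in the support of some $w\in W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that (a) fails, and let $e=\dim F$. Let $K$ be the cone generated by the rays of $V$ in $F$. It has dimension $e$, since $F$ is not deficient, and $K\ne F$, since $F$ is not complete. Hence $e\ge2$, and some facet of $K$ is defined by a linear function $y$ that is nonnegative on $K$ and negative somewhere on $F$. Choose a set $B$ of $e-1$ linearly independent rays of $V$ on this facet.

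\emph{The rays of $B$ are light.} Let $u\in B$. By Fact~\ref{fact}(2), applied to the ray $u$, it has a neighbor $v$ in $F$ with $y(v)<0$. Then $v\notin V$. As $V$ is closed, $u$ is not heavy.

\emph{Every $i\in G$ lies in the support of more than $t$ rays of $B$.} Suppose that it lies in at most $t$ of these supports. The face $H=F_{\{i\}}$ is complete, so $H\subseteq K$ and $y\ge0$ on $H$. Therefore
\[
Q=\{z\in H:y(z)=0\}
\]
is a face of $H$, and hence of $F$. It contains all but at most $t$ rays of $B$, so $\dim Q\ge e-1-t$. Fact~\ref{fact}(2) gives a face $Q'\supset Q$ of $F$ with $\dim Q'=\dim Q+1$ and $y<0$ on $Q'\setminus Q$. The rays of $V$ in $Q'$ have $y\ge0$, so they all lie in $Q$. Thus $Q'$ is deficient. Its codimension in $F$ is at most $t$, so by Fact~\ref{fact}(1) it equals $F_S$ with $|S|\le t$. This is (a), a contradiction.

We now choose $W\subseteq B$ greedily. Since $|B|\le d$, for any nonempty subset of $G$ some ray of $B$ has more than a $t/d$ fraction of that subset in its support. After $k$ choices, fewer than $ne^{-kt/d}\le1$ coordinates of $G$ remain uncovered, where $e^{(\cdot)}$ denotes the exponential function. This gives (b).
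\end{proof}

We apply the lemma along a chain of faces. The chain itself depends on the rays missing from $V$, but the set $W$ describes a long initial part of it.

\begin{theorem}
\label{thm:seeds}
A closed set of rays that contains all seeds contains every ray.
\end{theorem}
\begin{proof}
Let $V$ be such a set, and suppose that $C$ is not complete. Put $F^0=C$. For $j=1,\dots,\nu$, proceed as follows. If $(F^{j-1})_{\{j\}}$ is not complete, call $j$ \emph{fixed} and let $F^j$ be this face. Otherwise call $j$ \emph{skipped} and let $F^j=F^{j-1}$.

No $F^j$ is complete. If $i\le j$ is skipped, then $(F^j)_{\{i\}}$ is complete, because it is a face of the complete face $(F^{i-1})_{\{i\}}$.

Let $x\notin V$ be a ray of $F^\nu$. A coordinate that vanishes on $x$ cannot be skipped, so it is fixed and vanishes on $F^\nu$. Hence $F^\nu$ is the ray $x$, which is deficient. We can thus take the least $j$ such that $(F^j)_S$ is deficient for some $S$ with $|S|\le t$. If $j=0$, this is a deficient test face, which is impossible.

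If $j\ge1$, apply Lemma~\ref{lem:key} to $F^{j-1}$, with $G$ the set of skipped coordinates smaller than $j$. Alternative (a) fails by the choice of $j$, so we obtain a set $W$ as in (b). Every fixed coordinate smaller than $j$ vanishes on $W$, because $W$ lies in $F^{j-1}$. No skipped coordinate smaller than $j$ vanishes on all of $W$. So $I(W,j-1)$ is exactly the set of fixed coordinates smaller than $j$, and
\[
F^{j-1}=C_{I(W,j-1)}.
\]
The choice of $j$ also implies $F^j\ne F^{j-1}$, so $j$ is fixed. Consequently $(F^j)_S=C_{I(W,j-1)\cup\{j\}\cup S}$ is a deficient test face, again a contradiction.
\end{proof}

The light rays, together with the heavy components that contain a seed, form a closed set containing all seeds. So every component of the heavy graph contains a seed.

\section{Enumeration and Memory Usage}
\label{sec:memory}

We first give an algorithm $\mathcal A_M$ with a cap $M\ge2$. It may print a ray several times. It either prints all rays, or reports an \emph{overflow} after printing more than $M$ distinct rays. Put
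\[
h=\sqrt{d\log n\log M}.
\]
If $h\ge d$, then $\mathcal A_M$ tries all sets of $d-1$ rows and prints the rays they determine. This takes $n^{O(h)}\poly(\ell)$ time and polynomial space. Assume from now on that $h<d$. Then $\log n\log M<d$, so $\log n\le h$ and $\log M\le h$. Set
\[
t=\lceil h\rceil,\qquad \tau=4\left\lceil h/\log M\right\rceil,\qquad k=\lceil(d/t)\ln n\rceil .
\]
These values stay fixed throughout the recursion. They satisfy
\begin{equation}
\label{eq:params}
t+\tau\log M+k\log M+(d/\tau)\log n=O(h).
\end{equation}

\paragraph*{Streams.}
A \emph{stream} is a deterministic procedure that prints rays, possibly with repetitions. In one \emph{pass}, that is, one execution, we can find the successor or predecessor of a given ray among those printed, while storing a constant number of rays. We can therefore loop over the distinct rays of a stream with one pass per iteration.

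To \emph{check} a stream, we run this loop for at most $M+1$ iterations. If it finds $M+1$ distinct rays, we repeat it, send their lifts (Lemma~\ref{lem:minors}) directly to the output, and abort the whole computation with an overflow.

\paragraph*{The algorithm.}
$\mathcal A_M$ runs the stream $\rays$ on the input system. It is defined together with two auxiliary streams.

\begin{description}
\item[$\light(L)$.] For each face $F$ in the family $\mathcal C$ of Lemma~\ref{lem:light}, run $\rays(L|F)$ and print those of its rays that are light in $L$.
\item[$\seeds(L)$.] For each set $W$ of at most $k$ rays of $\light(L)$, and each $j$ and $S$ as in Definition~\ref{def:seed}, print the spanning set of the test face.
\item[$\rays(L)$.] If $\dim L=1$, print the only ray. Otherwise:
\begin{enumerate}
\item Check $\light(L)$, and print its rays.
\item Check $\seeds(L)$, and print its rays.
\item For each distinct heavy ray $s$ of $\seeds(L)$: check $\walk(s)$, check $\rays(L/u)$ for each ray $u$ of $\walk(s)$, and print the rays of $\walk(s)$.
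\end{enumerate}
\end{description}

A neighbor query at $u$ is answered by one pass of $\rays(L/u)$, using Lemma~\ref{lem:minors}. The sets $W$ are generated as $k$-tuples over the light rays and a blank symbol, in lexicographic order. Once step~1 has succeeded, there are at most $(M+1)^k$ tuples, and advancing to the next one takes at most $k$ passes of $\light(L)$.

\begin{lemma}
\label{lem:correct}
If $\mathcal A_M$ overflows, it prints more than $M$ distinct rays of the input. Otherwise it prints all of them.
\end{lemma}
\begin{proof}
The first claim holds because the lifting is injective. For the second, we show by induction on the size that a call $\rays(L)$ without overflow prints all rays of $L$. Let $V$ be the set it prints. All recursive calls are on smaller systems, so they are correct. By Lemma~\ref{lem:light}, $\light(L)$ prints exactly the light rays, and hence $\seeds(L)$ prints all seeds.

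The checks in step~3 establish the hypotheses of Lemma~\ref{lem:walk}, so each walk prints a whole component. Every heavy ray of $V$ belongs to one of these components. Its heavy neighbors are thus in $V$, and so are its light neighbors. Therefore $V$ is closed, and Theorem~\ref{thm:seeds} applies.
\end{proof}

\begin{lemma}
\label{lem:time}
$\mathcal A_M$ runs in $n^{O(h)}\poly(\ell)$ time, whatever the number of rays.
\end{lemma}
\begin{proof}
Consider the recursive calls made directly by one call of $\rays$, including those made through its auxiliary streams and walks. Step~3 handles at most $M$ seeds, so by Lemma~\ref{lem:walk} there are at most $\alpha=M^{O(1)}$ calls on contractions. There are $O(M)$ passes of $\seeds$, and hence $O(Mk(M+1)^k)$ passes of $\light$. By Lemma~\ref{lem:light} and~\eqref{eq:params}, the number of calls on restrictions is at most
\[
\beta=O\bigl(Mk(M+1)^k\cdot n(n+1)^{4d/\tau}\bigr)=2^{O(h)}.
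\]

Let $R(\nu)$ be the largest total number of calls generated by a system of size at most $\nu$, with $R(\nu)=0$ for $\nu<1$. Then
\[
R(\nu)\le1+\alpha R\bigl((1-1/\tau)\nu\bigr)+\beta R(3\nu/4).
\]
Take $\lambda=\max\{\tau\ln(3\alpha),\ \log_{4/3}(3\beta)\}$, which is $O(h)$ by~\eqref{eq:params}. Both $\alpha(1-1/\tau)^\lambda$ and $\beta(3/4)^\lambda$ are at most $1/3$. Induction gives $R(\nu)\le3\nu^\lambda$, so there are $n^{O(h)}$ calls in total.

Apart from recursion, a call processes $O(M(M+1)^k(n+1)^{t+2})$ test faces, $O(\beta)$ candidate faces and $M^{O(1)}$ walk steps. This is $n^{O(h)}$ operations of cost $\poly(\ell)$ each. A printed ray is compared or forwarded by at most $n$ enclosing calls. Finally, an overflow repeats one check, which at most doubles the time.
\end{proof}

\begin{lemma}
\label{lem:space}
$\mathcal A_M$ uses $\poly(\ell)$ space.
\end{lemma}
\begin{proof}
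Each recursive call has smaller size, so the depth is at most $n$. A call stores the two sets describing its minor, $k+O(1)$ supports, a constant number of sets of coordinates and counters, and the state of a walk. Since $\log M\le h<d$, all this has polynomial size, as does the workspace for linear programming. While a pass is running, its caller only compares or forwards the rays printed. Thus a single stack of calls is active at any time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run $\mathcal A_2,\mathcal A_4,\mathcal A_8,\dots$ until one of them ends without overflow. By Lemma~\ref{lem:correct}, this happens at the latest when $M\ge m$, and by then every ray has appeared.

To remove repetitions, pause whenever a ray appears, replay the computation from the beginning up to this point, and print the ray only if it did not appear earlier. This uses a second stack and a step counter, so the space remains polynomial by Lemma~\ref{lem:space}. It at most squares the running time, up to a polynomial factor.

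Given $i\ge2$, let $M$ be the least power of two with $M\ge i$. By the end of $\mathcal A_M$, either more than $i$ distinct rays have been printed or the algorithm has stopped. Lemma~\ref{lem:time}, summed over the $\log M$ runs, gives the time bound.
\end{proof}

\begin{corollary}
\label{cor:applications}
The following can be listed with the time and space bounds of Theorem~\ref{thm:main}.
\begin{enumerate}
\item The vertices of a polytope in $\mathbb R^d$ given by $n$ inequalities, and more generally the vertices together with the extreme directions of a pointed polyhedron.
\item The facets of the convex hull of $n$ points in $\mathbb R^d$.
\item The minimal nonempty supports of the nonnegative solutions of $Sz=0$, where $S$ has $n$ columns and a kernel of dimension $d$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), a nonempty pointed polyhedron $\{x:Bx\le b\}$ gives the cone $\{(x,x_0):Bx\le x_0b,\ x_0\ge0\}$, whose rays are its vertices and extreme directions. For (2), work in the affine hull of the points; the facets correspond to the rays of the cone of affine functions that are nonnegative on them. For (3), take a basis of the kernel as the columns of $A$.
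\end{proof}

\section{Conclusions}

We showed that the vertices of an arbitrary polytope can be listed in polynomial space, with an exponent that grows like the square root of the dimension, up to logarithms of the input and output sizes. For these set systems, the exponential overhead of general low-memory listing~\cite{cgmv} is therefore avoidable whenever the output is sufficiently subexponential.

The bound gives no improvement over trying all bases when $\log n\log m\ge d$. The memory is polynomial, rather than proportional to the size of one solution as in the stateless algorithms of~\cite{cgmv}. The square root arises twice: in the trade-off between $t$ and $k$ in Lemma~\ref{lem:key}, and in the trade-off between the depth of the contractions and the number of faces in Lemma~\ref{lem:light}. We leave open whether polynomial space can be combined with quasi-polynomial total time, or with a delay that is subexponential independently of $m$.

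\end{document}
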